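\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\DeclareMathOperator{\Irr}{Irr}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\wt}{wt}
\newcommand{\cO}{\mathcal O}\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}\newcommand{\cV}{\mathcal V}
\newcommand{\la}{\lambda}\newcommand{\ka}{\kappa}
\newtheorem{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Isotypies]{Isotypies for principal blocks and for blocks with homocyclic defect groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

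\begin{abstract}
Brou\'e's isotypy conjecture predicts that a block with abelian defect group has the same character theory as its Brauer correspondent. In this paper we give a uniform method of constructing isotypies, by counting Galois covers of degenerating curves. As applications, we prove the conjecture for all principal blocks and, at odd primes, for all blocks with homocyclic defect groups.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a finite group and $p$ a prime. Let $B$ be a $p$-block of $G$ with abelian defect group $D$, and $b$ its Brauer correspondent in $N_G(D)$. The radical subgroup of every $B$-weight is conjugate to $D$, so Alperin's weight conjecture says that $B$ and $b$ have equally many irreducible Brauer characters.

\medskip\noindent{\bf Local-global conjectures.}
Feng, Yu and Zhang \cite{FYZ} classified radical subgroups of classical groups and of groups of type $\mathsf F_4$, as part of the program of proving the weight conjecture through the simple groups. A proof of the numerical conjecture has since been given in \cite{OA}. It does not compare the values of the characters of $B$ and $b$.

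Brou\'e \cite[Conj.~6.1]{Br90} conjectured that these blocks are \emph{isotypic}. This is the character-theoretic form of his abelian defect group conjecture. Fong and Harris \cite{FH} proved it for principal $2$-blocks. It is also known for symmetric groups \cite{Ro}, sporadic groups \cite{Ro,Sa15}, unipotent blocks at large primes \cite{BMM} and some small inertial quotients \cite{PU}; see the survey \cite{Sa20}. We prove the following.

\begin{mainthm}\label{A}
Every principal block with abelian defect group is isotypic to its Brauer correspondent.
\end{mainthm}

Recall that $D$ is \emph{homocyclic} if $D\cong(\mathbb Z/p^e)^r$ for some $e$ and $r$.

\begin{mainthm}\label{B}
Let $p$ be odd. Every $p$-block with homocyclic defect group is isotypic to its Brauer correspondent.
\end{mainthm}

In both cases $B$ and $b$ therefore have isomorphic centres, and the same Cartan and generalized decomposition matrices up to signs and basic sets \cite{Br90}. We do not prove the whole conjecture: non-principal $2$-blocks are not treated, and non-homocyclic defect groups are treated only under Hypothesis (S) below. The classification of finite simple groups enters through \cite{KM}, \cite{He}, \cite{FH} and the structure of groups with abelian Sylow subgroups.

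\medskip\noindent{\bf Method.}
We attach to each labelled graph a polynomial in the character values of $B$ and its local blocks. It counts covers of a curve with prescribed monodromy at the nodes. We follow this count to the generic curve in characteristic $p$. There the covers that do not come from $N_G(D)$ define a divisor, and a theorem of Franchetta type makes their number $p$-adically small. This matches the characters belonging to $D/\Phi(D)$. A lattice argument supplies the others, after a correction governed by the transitive linear groups.

The idea of combining inseparable fields of moduli with degrees of divisors is due to \cite{OA}. Lemma~\ref{slope} and Proposition~\ref{few} are variants of the genus estimate of that paper, whose main theorem we do not use. Our differential forms are the deformation data of Raynaud and Wewers \cite{Ra,We}, and Proposition~\ref{spec} is a decomposition of Dwork--Robba type \cite{DR}. The reconstruction from graph invariants follows Lov\'asz \cite{Lo}. The gluing in Section~\ref{S2} goes back to Puig--Usami \cite{PU} and Watanabe \cite{Wa}.

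\medskip\noindent{\bf Structure of this paper.}
Section~\ref{S2} contains preliminaries. Section~\ref{S3} states the main congruence and its consequence for characters. Section~\ref{S4} studies the reduction of covers, and Section~\ref{S5} proves the congruence. Theorems~\ref{A} and~\ref{B} are proved in Section~\ref{S6}.

\section{Preliminaries}\label{S2}

\noindent{\bf Notation.}
From now on $p$ is odd. Let $\cO$ be the valuation ring of $\overline{\mathbb Q}_p$ and $k$ its residue field. Fix compatible roots of unity, and hence an isomorphism $\log\colon\mu_p\to\mathbb F_p$.

Fix a maximal $B$-Brauer pair $(D,e_D)$. The inertial quotient $E=N_G(D,e_D)/C_G(D)$ is a $p'$-group. For $Q\le D$ and $u\in D$ put
\[G_Q=C_G(Q),\quad E_Q=C_E(Q),\quad \hat Q=C_D(E_Q),\quad Qu=Q\langle u\rangle .\]
Then $D=\hat Q\times[D,E_Q]$, and we inflate characters of $\hat Q$ to $D$. Define $e_Q$ by $(Q,e_Q)\le(D,e_D)$, and let $R_G(Q)=\mathbb Z\Irr(e_Q)$.

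\subsection{Isotypies}
Let $\chi$ be a class function in the block $e_Q$. Its \emph{$u$-section} $d^u\chi$ is the function on $G_{Qu}$ with value $\chi(use_{Qu})$ at $p$-regular $s$, and $0$ elsewhere. Write $t_u$ for translation by $u$. Brauer's second main theorem gives
\begin{equation}\label{sec}
\chi=\sum_{u\in D}\frac{\Ind_{G_{Qu}}^{G_Q}(t_ud^u\chi)}{|E_Q:E_{Qu}|},\qquad
\|\chi\|^2=\sum_{u\in D}\frac{\|d^u\chi\|^2}{|E_Q:E_{Qu}|}.
\end{equation}
We use three facts about $\chi\in\Irr(e_Q)$.
\begin{itemize}
\item $d^u\chi\ne0$ for all $u\in D$ \cite{Br68}.
\item If $\eta$ is an $E_Q$-stable virtual character of $D$, then $d^u(\eta*\chi)=\eta(u)d^u\chi$ defines a virtual character $\eta*\chi$ \cite{BP}.
\item The number $a(\chi)=|G_Q|/\chi(1)$ has $p$-part $|D|$ \cite{KM}.
\end{itemize}

\begin{defn}
Let $H$ be a finite group with a block having the same $D$ and $E\le\Aut(D)$. An \emph{isotypy} is an $E$-equivariant family of bijective isometries $J^Q\colon R_H(Q)\to R_G(Q)$, $Q\le D$, whose linear extensions satisfy
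\begin{equation}\label{iso}
d^uJ^Q=J^{Qu}d^u\qquad(u\in D).
\end{equation}
\end{defn}
Each $J^Q$ is then a perfect isometry \cite[\S4]{Br90}.

By the theory of blocks with normal defect group \cite[\S6.14]{Li}, $b$ is isotypic to a block of $L=D\rtimes\tilde E$. Here $\tilde E$ is a central extension of $E$ by a cyclic $p'$-group, which we may enlarge, and the block is given by a faithful linear character $\theta$ of that cyclic group. Tildes denote preimages in $\tilde E$, and characters of subgroups of $L$ always lie over $\theta$. The irreducible characters of $L$ are the induced characters $(\la,\rho)$, with $\la\in\Irr(D)$ up to conjugacy and $\rho\in\Irr(\tilde E_\la)$.

\medskip\noindent{\bf Hypothesis (S).}
\emph{There are normal subgroups $K_i$ of $G$ whose product is direct and has index prime to $p$, such that $D=\prod_iD_i$ with $D_i\le K_i$ homocyclic, of exponent $p^{e_i}$.}

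\begin{thm}\label{main}
Under {\rm(S)}, the blocks $B$ and $b$ are isotypic.
\end{thm}

We assume (S) from now on. It is inherited by the blocks $e_Q$.

\subsection{Gluing local isometries}
The following consequence of the Cauchy--Schwarz inequality is used repeatedly.
\begin{itemize}
\item[(N)] Two signed irreducible characters are equal if they agree on sections that carry more than half of the squared norm.
\end{itemize}

\begin{lem}\label{glue}
Let $Z\le D\cap Z(H)$, and let $(J^Q)_{Q\not\le Z}$ satisfy the conditions of an isotypy. Define $\Delta\xi$ by $d^u\Delta\xi=J^{\langle u\rangle}d^u\xi$ for $u\notin Z$, and $d^u\Delta\xi=0$ for $u\in Z$. If $\xi\in R_H(1)$ and $d^u\xi=0$ for all $u\in Z$, then $\Delta\xi\in R_G(1)$.
\end{lem}
\begin{proof}
Define integers $c(Q)$, for $Q\not\le Z$, by $\sum_{Q\le P}c(Q)=1$ for all $P\not\le Z$. For $u\notin Z$, M\"obius inversion shows that $\sum_{Qu=P}c(Q)$ is $1$ if $P=\langle u\rangle$ and $0$ otherwise. Let $\xi_Q$ be the component of $\Res\xi$ in $R_H(Q)$. Then $d^u\xi_Q$ depends only on $u$ and $Qu$, and vanishes for $u\in Z$. So \eqref{sec} gives
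\[\sum_Qc(Q)\,|E_Q|\Ind_{G_Q}^GJ^Q\xi_Q=|E|\,\Delta\xi .\]
On the other hand, $|G|_p$ times a Brauer character, extended by zero, is a virtual character. Hence the multiplicities of $|G|_p\Delta\xi$ are algebraic integers. Since $p\nmid|E|$, the lemma follows.
\end{proof}

\begin{lem}\label{W}
Put $Z_0=D\cap Z(G)$ and $Z=C_D(E)$. Suppose that $e_Q$ is isotypic to its Brauer correspondent for all $Q\not\le Z_0$.
\begin{enumerate}[\rm(1)]
\item There are unique bijective isometries $W_{Q,Q'}\colon R_G(Q')\to R_G(Q)$, for $Q\not\le Z_0$ and $Q\le Q'\le\hat Q$, with $W_{Q,Q}=1$ and $d^uW_{Q,Q'}=W_{Qu,Q'u}d^u$. They are transitive and equivariant, and $W_{Q,Q'}=1$ if $G_Q=G_{Q'}$.
\item If $Z\ne Z_0$, there is a bijective isometry $W\colon R_G(Z)\to R_G(1)$, commuting with $\zeta*$ for $\zeta\in\Irr(Z)$, with $d^uW=W_{\langle u\rangle,Zu}d^u$ for $u\notin Z_0[D,E]$.
\end{enumerate}
\end{lem}
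\begin{proof}
(1) An isotypy for $e_Q$ gives the map $J^Q(J^{Q'})^{-1}$. If $Q<Q'$, the sections $u\in Q$ carry at most $1/p$ of the squared norm of an irreducible character of $G_{Q'}$, because $Q'$ is central there. Uniqueness follows from (N) by downward induction on $Q$, and implies the rest.

(2) Apply Lemma~\ref{glue} to $H=G_Z$, the subgroup $Z_0$ and the maps $W_{Q,QZ}$. Let $\psi\in\Irr(e_Z)$. The virtual characters $\Delta((\zeta-1)*\psi)$, for $1\ne\zeta\in\Irr(Z/Z_0)$, have squared norm $2$ and mutual inner products $1$. Their number is even. So they have a unique common signed constituent, which we call $-W\psi$. By uniqueness $W$ commutes with every $\zeta*$, and $\Delta((\zeta-1)*\psi)=(\zeta-1)*W\psi$. This is the stated relation. The map $W$ is injective by (N). An irreducible character orthogonal to its image would have zero $u$-section for $u\in Z\setminus Z_0$, which is impossible.
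\end{proof}

\begin{rmk}\label{central}
Let $Q\le Z_0<D$ with $Z_0$ central in $G_Q$. Suppose that a bijective isometry $J\colon R_L(Q)\to R_G(Q)$ commutes with $\zeta*$ for $\zeta\in\Irr(\hat Q)$, and that $d^uJ=J^{Z_0u}d^u$ for $u\notin Z_0$. Then $d^uJ=Jd^u$ for $u\in Z_0$. Indeed, comparing $u$ with $zu$ shows that $J$ commutes with translation by $z\in Z_0$. It commutes with the projection onto the sections in $Z_0$, and hence with $d^1$, by averaging over $\zeta$.
\end{rmk}

\section{Graph invariants of blocks}\label{S3}

Put $V=\Omega_1(D)$, $|D|=p^d$ and $|V|=p^r$. For $u=\prod u_i$ with $u_i\in K_i$ and $u_i^{p^{e_i}}=1$, let $\iota(u)=\prod u_i^{p^{e_i-1}}$. The map $\iota$ commutes with conjugation and identifies $D/\Phi(D)$ with $V$.

Let $Q\le V$ and $x\in V$. For $\chi$ in the block $e_Q$, let $\delta^x\chi$ be the function in the block $e_{Qx}$ whose $u$-section is $d^u\chi$ if $\iota(u)=x$, and $0$ otherwise. Thus, for $\chi'\in\Irr(e_{Qx})$,
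\begin{equation}\label{edge}
\langle\delta^x\chi,\chi'\rangle=\frac1{|G_{Qx}|}\sum_{y\in G_{Qx},\ \iota(y_p)=x}\chi(y)\chi'(y^{-1}).
\end{equation}
Let $\bar R_L(Q)\subset R_L(Q)$ be spanned by the characters trivial on $\Phi(D)$.

\begin{defn}
A \emph{Frattini system} is an $E$-equivariant family of isometric embeddings $I^Q\colon\bar R_L(Q)\to R_G(Q)$, $Q\le V$, with $\delta^xI^Q=I^{Qx}\delta^x$ for all $x\in V$.
\end{defn}

A \emph{labelled graph} $\Gamma$ is a finite connected graph with even valencies, with loops and multiple edges allowed, carrying the following data.
\begin{itemize}
\item Each vertex $v$ has a genus $g_v\ge3$ and a subgroup $Q_v\le V$. At least one vertex, the \emph{root}, has $Q_v=V$.
\item Each edge $v\to v'$ has a label $(x,h)\in V\times N_G(D,e_D)$ with $Q_{v'}={}^h(Q_vx)$.
\end{itemize}
Put $h_v=2g_v-2+\operatorname{val}(v)$ and $2g-2=\sum_vh_v$. Define
\[Z_G(\Gamma)=\sum_{(\chi_v)}\ \prod_va(\chi_v)^{h_v}\prod_{v\to v'}\langle{}^h(\delta^x\chi_v),\chi_{v'}\rangle,\]
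where the \emph{state} $(\chi_v)$ runs through $\prod_v\Irr(e_{Q_v})$. Define $Z_N(\Gamma)$ in the same way for the block $b$ of $N=N_G(D)$.

\begin{thm}\label{cong}
There is a constant $c$, depending only on $G$, such that if $p^M$ divides every $h_v$, then
\[Z_G(\Gamma)\equiv Z_N(\Gamma)\pmod{p^{(2d-r)(g-1)+M-c}\cO}.\]
\end{thm}

This is proved in Section~\ref{S5}. We first draw the consequence.

\begin{prop}\label{frat}
A Frattini system exists.
\end{prop}
\begin{proof}
The number $\beta(\chi)=|V|\langle\delta^1\chi,\chi\rangle$ is an integer, since it equals $\langle\eta*\chi,\chi\rangle$ for the regular character $\eta$ of $D/\Phi(D)$. Adding a loop with label $(1,1)$ at $v$ raises $g$ by one and multiplies each term by $a(\chi_v)^2\beta(\chi_v)/p^r$.

Given $\Gamma$, add $\ell_v$ such loops at $v$, where $h_v+2\ell_v=2(p-1)p^M$. Divide by $p^{d\sum h_v+(2d-r)\sum\ell_v}$ and let $M\to\infty$. The limit is
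\[Z^0_G(\Gamma)=\sum_{(\chi_v)}\prod_v\beta(\chi_v)^{-h_v/2}\prod_{v\to v'}\langle{}^h(\delta^x\chi_v),\chi_{v'}\rangle,\]
summed over the states with all $\beta(\chi_v)$ prime to $p$. Theorem~\ref{cong} gives $Z_G^0=Z_N^0=Z_L^0$.

Let $\mathcal C$ be the disjoint union, over $Q\le V$, of the sets of irreducible characters in $\bar R_L(Q)$. For two of them with the same $Q$,
\[|V|\langle\delta^1\psi,\psi'\rangle\equiv\psi(1)\psi'(1)/|E_Q|\not\equiv0\pmod p .\]
Consider graphs with vertex set $\mathcal C$, even valencies and arbitrary genera. They form a monoid under superposition, and each state contributes a multiple of a multiplicative function on it. Let $\Gamma_0$ have genera $3$ and contain twice every labelled edge on which the identity state is non-zero. It is connected.

Now apply Dedekind's independence theorem to the identity $Z^0_G(\Gamma_0+\Gamma)=Z_L^0(\Gamma_0+\Gamma)$. All states with the same multiplicative function as the identity state have the same non-zero coefficient. So some state $\psi\mapsto\chi_\psi$ for $G$ has this function. Varying the genera shows that $\beta(\chi_\psi)=\beta(\psi)$. Doubled edges show that the edge factors agree up to sign, and cycles show that these signs form a coboundary. Hence there are signed characters $I\psi=\pm\chi_\psi$ with
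\[\langle{}^h(\delta^xI\psi),I\psi'\rangle=\langle{}^h(\delta^x\psi),\psi'\rangle\qquad(\psi,\psi'\in\mathcal C).\]
The right sides determine $\psi$, so the $\chi_\psi$ are distinct and $I$ is isometric. The projection of ${}^h(\delta^xI\psi)$ to the image of $I$ is $I({}^h(\delta^x\psi))$. Since $\sum_{x\in V/E_Q}\|\delta^x\chi\|^2=1$ for both $\chi=\psi$ and $\chi=I\psi$, this projection loses nothing. This proves compatibility and equivariance.
\end{proof}

\section{Reduction of covers}\label{S4}

Let $\cO_0$ be a complete discrete valuation ring of characteristic $0$ with residue field $k$, containing the $|G|$-th roots of unity. Let $\cO'$ be a discrete valuation ring essentially of finite type over $\cO_0$, with the same uniformizer $\varpi$ and residue field $\ka'$. Let $\mathcal X$ be a stable marked curve of genus $g$ over $\cO'$, with smooth generic fibre $X$.

A \emph{cover} $Y\to X$ is a compactified $G$-torsor over the complement of the marked points. Let $\mathcal Y$ be the normalization of $\mathcal X$ in $Y$. After enlarging $\cO_0$, its special fibre $\bar Y$ is reduced \cite{Ep}. A component $Y'$ of $\bar Y$ has a stabilizer $H$ and an inertia group $A\unlhd H$, which is a $p$-group.

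Let $z\in Y'$ lie over a smooth point of the special fibre of $\mathcal X$. Write $G_z$ for its inertia group, and $\gamma$ for the monodromy at a point over a marked point that specializes to $z$. If there is no such point, put $\gamma=1$. If $A\unlhd G_z$, then purity and Abhyankar's lemma, applied to the local quotient by $A$, give $G_z=A\langle\gamma\rangle$ and $\gamma_p\in A$. We call $z$ \emph{clean} if $A\unlhd G_z$ and $\gamma\in C_G(A)$. If $A$ is abelian and $z$ is clean, then $G_z$ is abelian, so $z$ stays clean after extending the base.

\subsection{Almost all points are clean}
Let $X_j$ be a smooth curve of genus $g_j\ge3$ over $\ka'$, with marked divisor $\cD$. Its bundle $\cE=\Omega_{X_j/k}(\log\cD)$ of absolute differentials is an extension of $\omega(\cD)$ by $\Omega_{\ka'/k}\otimes\cO_{X_j}$. The connecting map
\[\mathrm{KS}\colon H^0(\omega^2(\cD))\to\Omega_{\ka'/k}\]
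is the cotangent map of the classifying morphism. On a curve over $X_j$, logarithmic poles are taken along the reduced preimage of $\cD$.

\begin{lem}\label{slope}
Let $\dim\ker\mathrm{KS}\le s$, and let $\pi\colon C\to X_j$ be a finite map of degree $m$ from a regular integral curve. Divide all degrees on $C$ by $m$.
\begin{enumerate}[\rm(1)]
\item Every subsheaf of $\pi^*\cE$ has slope at most $s+2g_j$.
\item $\deg\Omega_{C/k}(\log)\ge\deg\cE-c_1$, where $c_1=(s+2g_j)\log_pm$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Extend scalars to an algebraic closure and normalize a reduced component of $C$. Let $\mathcal W$ be the maximal destabilizing subsheaf, of slope $\alpha$, and let $\mathcal I$ be the image of $\cE^\vee\to\pi_*\mathcal W^\vee$. Line subsheaves of $\mathcal I$ have degree at most $-\alpha$. By Riemann--Roch, every bundle has a line subsheaf of degree at least its slope minus $g_j$. Apply this to $\mathcal I$ and then to $\mathcal I^\vee$. We obtain a line bundle $\mathcal L\subset\cE$ with $\deg\mathcal L\ge\alpha-2g_j$. If $\deg\mathcal L>0$, then $\mathcal L$ injects into $\omega(\cD)$. So $H^0(\mathcal L\otimes\omega)$ injects into $\ker\mathrm{KS}$, and $\deg\mathcal L\le s$.

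(2) Put $\epsilon(C)=\deg\Omega_{C/k}(\log)-\deg\cE$. This is non-negative if $\pi$ is separable. Otherwise let $C_1$ have function field $\ka'(X_j)\ka'(C)^p$. Locally $\cO_C=\cO_{C_1}[y_i]/(y_i^p-a_i)$, where the $y_i$ lift a $p$-basis of the residue extension and, at a ramified point, include a uniformizer. So the map from the pull-back of $\Omega_{C_1/k}(\log)$ to $\Omega_{C/k}(\log)$ has locally free cokernel $\mathcal Q$, and its kernel is the Frobenius pull-back of $\mathcal Q$. Thus
\[\epsilon(C)-\epsilon(C_1)=(1-p)\deg\mathcal Q.\]
Also $\mathcal Q$ is the quotient of $\Omega_{C/k}(\log)$ by the saturated image of $\pi^*\cE$, and the kernel on $\pi^*\cE$ has rank at most $\log_pm$. By (1), $\deg\mathcal Q\le\epsilon(C)+c_1$. Hence $p\,\epsilon(C)\ge\epsilon(C_1)-(p-1)c_1$, and induction applies.
\end{proof}

\begin{prop}\label{few}
Suppose that the normalized components of the special fibre of $\mathcal X$ satisfy the hypothesis of Lemma~\ref{slope}. Then the total degree of the points that are not clean is bounded in terms of $G$, $g$ and $s$, independently of the number of marked points.
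\end{prop}
\begin{proof}
Let $C$ be the normalization of $\bar Y$, and put $\delta_z=\dim_{\ka'}(\cO_C/\cO_{\bar Y})_z$. Take the closure in $\mathcal Y$ of the reduced preimage of the marked points. For $z$ on it, let $\epsilon_z$ be the excess over $\deg z$ of the degree of its special fibre at $z$; elsewhere put $\epsilon_z=0$. Flatness and the Riemann--Hurwitz formula give
\[\deg\Omega_{C/k}(\log)\le|G|\,(2g-2+\#\{\text{marked points}\})-\sum_z(\delta_z+\epsilon_z).\]
So Lemma~\ref{slope}(2) bounds the sum. If $\delta_z=\epsilon_z=0$, a single component passes through $z$, so $A\unlhd G_z$. At most one prime over a marked section passes through $z$, so $\gamma$ is central in $G_z$.
\end{proof}

\subsection{Abelian inertia}
Let $R$ be the completed strict henselization of $\mathcal X$ at a closed point, and $R'$ that of $\mathcal Y$ at a point $z$ above it. Let $\partial$ be a continuous $\cO_0$-derivation of $R$, logarithmic along the marked section. It preserves $R'[1/p]$.

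Assume that the inertia group $A$ of every height one prime of $R'$ over $\varpi$ is abelian of exponent dividing $p^e$. For $\la\in\Irr(A)$ choose a function $y_\la\ne0$ on which $A$ acts by $\la$. Let $\theta_\la$ be the residue of $p^e\partial y_\la/y_\la$ at that prime, and $e_\la$ the idempotent of $\la$.

\begin{prop}\label{spec}
\begin{enumerate}[\rm(1)]
\item $\theta_\la$ is integral over $R$, and so has a value $\theta_\la(z)$.
\item For each $a$, the idempotent $\varepsilon_a=\sum_{\theta_\la(z)=a}e_\la$ is independent of the prime.
\item At a marked point with parameter $t$, and for $\partial=t\,d/dt$, the $\varepsilon_a$ are the spectral idempotents of $\gamma_p^{p^{e-1}}$, indexed by the logarithms of the eigenvalues. In particular $\gamma_p^{p^e}=1$.
\end{enumerate}
\end{prop}
\begin{proof}
Put $\nabla=p^e\partial$. At each prime, let $S$ be the completed valuation ring of the fixed field of $A$. It is unramified over $R$, so the lattice $\bigoplus_\la Sy_\la$ is $\nabla$-stable. The elements of $R'[1/p]$ lying in all these lattices form a finite $\nabla$-stable $R$-module $\Lambda$. On $\Lambda/\varpi\Lambda$ the operator $\nabla$ is $R$-linear, with generic eigenvalues $\theta_\la$. This gives (1).

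The ring $R\langle\nabla\rangle$ is commutative modulo $p$, so $p^j$-th powers are central modulo $p^j$. Let $P\in R[T]$ lift the minimal polynomial of $a$. The Fitting decompositions of the $R$-linear maps $P(\nabla)^{p^j}$ on $\Lambda/p^j\Lambda$ are compatible. They give an $R$-linear projector $\Pi_a$ onto the part where $P(\nabla)$ is topologically nilpotent, and $\Pi_a$ is a limit of elements of $R\langle\nabla\rangle$. It acts on $Sy_\la$ as $1$ if $\theta_\la(z)=a$, and as $0$ otherwise.

By Galois theory, $\Pi_a$ is uniquely a combination of elements of $G_z$ with coefficients in the fraction field of $R'$. Completing at any one of the primes identifies this combination with $\varepsilon_a$. This proves (2). For (3), $\Pi_a$ preserves the powers of a prime over $t$, of ramification index $m$, and $\nabla$ acts on $t^{j/m}$ by $p^ej/m$.
\end{proof}

\section{Proof of the congruence}\label{S5}

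Fix $\Gamma$ and $M$, and put $s=(2d-r)(g-1)+M$. Let $n$ be $p-1$ times a power of $p$ that is large in terms of $G$, $\Gamma$ and $s$. ``Bounded'' means bounded independently of $n$.

\subsection{The topological count}
Let $z_Q$ be the sum of the terms of $e_Q$ whose coefficients are units. Its support consists of $p$-regular elements whose class defect groups are $G_Q$-conjugate into $D$. Put $y_{Q,u}=\operatorname{Tr}_{G_{Qu}}^{G_Q}(uz_{Qu})$. Modulo the maximal ideal, its central character is $|E_Q:E_{Qu}|$ on $e_Q$ and $0$ on the other blocks of $G_Q$.

Glue surfaces $X_v$ of genus $g_v$ along circles according to $\Gamma$. On $X_v$ mark $n$ \emph{probes}, with weight $z_1$. For each $u\in D$ with $\iota(u)\in Q_v$, mark on $X_v$ a further family of $n$ points, with weight $y_{Q_v,u}$.

We count covers $\varphi$ together with a reduction to $G_{Q_v}$ over each $X_v$. Along an edge labelled $(x,h)$, the reduction at $v$ must be induced from the one at $v'$ conjugated by $h$, and the monodromy must satisfy $\iota(\gamma_p)=x$. Each marked point contributes the coefficient of its monodromy in its weight, and $\varphi$ contributes $|G|/|\Aut\varphi|$.

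By Frobenius's formula, the number of $G_{Q_v}$-torsors on the unmarked $X_v$, framed on each boundary circle and with boundary monodromies $\gamma_j$, is $\sum_\chi a(\chi)^{h_v}\prod_j\chi(\gamma_j)$. A marked point multiplies each term by a central character. By \eqref{edge} and the choice of $n$, the count is congruent to $|G|Z_G(\Gamma)$ modulo $p^s$.

For $N$ we restrict all weights to $C_N(Q_v)$ and obtain $|G|Z_N(\Gamma)$. Everything below applies to $N$ as well.

\subsection{Weights attached to valuations}
Let $\cM$ be the stack over $\cO$ of stable genus $g$ curves with these families of points, each family unordered. Let $\cS\to\cM$ parametrize the curves glued from smooth curves $X_v$ according to $\Gamma$. Let $F$ be the function field of $\cM$. We consider the finitely many covers $\varphi$ of the generic curve over $\bar F$.

All valuations $\nu$ of $\bar F$ considered extend that of $\cO$, and may have any rank. We call $\nu$ \emph{admissible} if it comes with a lift of its centre to $\cS_k$. Let $\mathfrak D_\nu$ be its decomposition group, fixing the lift when there is one.

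Let $Y_\nu\to X_\nu$ be the special fibre of the normalization of the stable model in $\varphi$. By the reduced fibre theorem \cite{BLR}, this normalization is finitely presented with reduced fibres, so it is compatible with coarsening $\nu$. Its Milnor fibres, that is, the generic fibres of its strict localizations along any specialization of the base, are connected \cite[18.9.7]{EGA}.

We call $\varphi$ \emph{$w$-abelian} if the inertia groups of the components of $Y_w$ are conjugate into $D$. For such a component $Y'$, let $A_i$ be the projection of $A$ to $K_i$. It is the inertia group of the quotient cover $Y/\prod_{j\ne i}K_j$, and we apply Proposition~\ref{spec} to these quotients. For $\la\in\Irr(A_i)$, let $\omega_\la$ be the reduction of $p^{e_i}dy_\la/y_\la$.

Let $Z$ be the smooth Galois cover with group $H/C_H(A)$ of the component of $X_w$ below $Y'$. By Hilbert's Theorem 90, the reduction of $y_\la^{p^{e_i}}$, suitably scaled, descends modulo $p^{e_i}$-th powers to a function $f_\la$ on $Z$. Then $\omega_\la=df_\la/f_\la$. We call $\varphi$ \emph{$w$-tame} if, in addition, all the groups $H/C_H(A)$ are $p'$-groups.

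Let $\nu$ be an admissible refinement of $w$, possibly $w$ itself, and let $z\in Y_\nu$ lie over the node of an edge $v\to v'$. Let $\partial$ be dual to a local generator of the dualizing sheaf with residue $1$ on the side of $v$. A \emph{branch} at $z$ is a valuation on the function field of some $Y'$, composed of the valuation of a component of $Y_\nu$ and a place of that component at $z$. It has \emph{label} $\prod x_i\in\prod A_i$ if $\omega_\la(\partial)$ is integral there with residue $\log\la(x_i)$, for all $i$ and all $\la\in\Irr(A_i)$.

A \emph{structure} is a family of locally constant $G$-maps $f_v$ from $Y_\nu\times_{X_\nu}X_v$ to the set of conjugates of the inclusion $Q_v\to G$. At every $z$ over an edge labelled $(x,h)$ we require that
\begin{itemize}
\item $f_v(z)(y)=f_{v'}(z)({}^hy)$ for $y\in Q_v$, and
\item all branches at $z$ have label $f_{v'}(z)({}^hx)$.
\end{itemize}
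The marked points contribute to a structure as in the topological count. Let $\wt_{w,\nu}(\varphi)$ be the resulting sum over structures, multiplied by $|G|/|\Aut\varphi|$.

Suppose that all marked points are clean at $w$. The \emph{outline} of $\varphi$ consists of the groups $A$, the curves $Z$ and the forms $\omega_\la$, with their $G$-action. It also records which points of the curves $Z$ come from a common point of $Y_w$, and the $C_G(A)$-class of $\gamma$ over each marked point other than a probe.

A function of valuations is \emph{constructible} if it is locally constant for the topology generated by the conditions $\nu(a)\ge0$ and $\nu(a)>0$.

\begin{lem}\label{wt}
\begin{enumerate}[\rm(1)]
\item If $\varphi$ is $\nu$-abelian, then it is $w$-abelian and $\wt_{w,\nu}(\varphi)=\wt_{\nu,\nu}(\varphi)$.
\item Being $\nu$-abelian is constructible in $\nu$, and so is $\wt_{\nu,\nu}(\varphi)$.
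\item If $\varphi$ is $w$-tame, then $\wt_{w,\nu}(\varphi)$ is constructible in $\nu$ and is unchanged by admissible refinement of $\nu$.
\item If all marked points are clean at $w$, then $\wt_{w,\nu}(\varphi)$ depends only on the outline, on $|\Aut\varphi|$ and on the $G$-classes at the probes.
\end{enumerate}
\end{lem}
\begin{proof}
(1) An inertia group $A$ at $w$ lies in the corresponding group $A'$ at $\nu$, and an eigenfunction for $A_i'$ is one for $A_i$. So the form of $\la'\in\Irr(A_i')$ is the reduction of the form of $\la'|_{A_i}$. The two notions of label therefore agree.

(2) The model and the finitely many functions $y_\la$ descend to a finitely generated subring of the valuation ring. Components of fibres, inertia groups and values at branches are constant on a constructible subset of its spectrum containing the centre of $\nu$.

(3) By tameness, $Z$ is unramified at the valuations of the components of $X_\nu$. So $\partial f_\la/f_\la$ is integral at them, and constructibility follows as in (2). This function is regular on the generic fibre by Proposition~\ref{spec}(1). Hence it is regular on the normalized closure of $Y'$ near the node. Its value at a branch is the order of the reduction of $f_\la$ divided by a ramification index prime to $p$, up to sign. This lies in $\mathbb F_p$, so every branch has a label.

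The idempotents $\varepsilon_a$ agree at intersection points of $Y_w$, by Proposition~\ref{spec}(2). Since Milnor fibres are connected, all branches at $z$ have the same label, and this label is preserved when $z$ is specialized.

Now let $\nu'$ refine $\nu$. Then $Y_\nu$ and $Y_{\nu'}$ are the generic and closed fibres of a proper family over a strictly henselian valuation ring. A structure on the closed fibre extends uniquely to the family.

Conversely, take a structure on the generic fibre and a closed point $z'$. Away from the nodes, $f_v$ is constant on the Milnor fibre at $z'$. Over a node, $f_v$ and the restriction of $f_{v'}$ glue to a locally constant function on the Milnor fibre. So do $f_{v'}({}^hx)$ on the side of $v'$ and the label of $z'$ on the side of $v$. Both functions are constant, and the structure extends.

(4) Suppose that a structure has non-zero weight. We claim that along the closure of $Y'$ the maps $f_v$ take their values in $\prod A_i$. If this closure dominates $X_v$, each of its connected components over $X_v$ meets the fibres over all marked points of $X_v$. At a point of the family $u$ we have $f_v(\iota(u))=\iota(\gamma_p)$, and $\gamma_p\in A$. Over the nodes the claim follows from the edge conditions.

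Thus $f_v$ is $C_H(A)$-invariant and descends to the normalized model of $Z$. By connectedness of Milnor fibres, the identifications that produce $Y_\nu$ from the normalized closures of the $Y'$ are generated by specializations of those in $Y_w$. So the structures and their weights can be read from the outline.
\end{proof}

\subsection{Passing to the generic curve}
Let $q_e$ be the equations of the nodes at the generic point of $\cS_k$. For $t\ge0$, let $\nu_t$ be the monomial valuation with $\nu_t(p)=1$ and $\nu_t(q_e)=t$. The functions $t\mapsto\nu_t(a)$ are piecewise affine. Their germs to the right and left of $t$, and at infinity, define valuations $\nu_{t\pm}$ and $\nu_\infty$. We keep these names for extensions to $\bar F$. All are admissible except $\nu_0$, whose centre is the generic point of $\cM_k$. Put
\[\Psi(\nu)=\sum_{\varphi\ \nu\text{-abelian}}\wt_{\nu,\nu}(\varphi).\]
Call $\varphi$ \emph{$w$-good} if it is $w$-tame, its marked points are clean, and its orbit under the inertia group of $w$ has length less than $p^s$.

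\begin{lem}\label{negl}
Let $w=\nu_t$ with $t$ rational, and let $\nu\in\{\nu_t,\nu_{t\pm}\}$ be admissible. Then
\[\Psi(\nu)\equiv\sum_{\varphi\ w\text{\rm-good}}\wt_{w,\nu}(\varphi)\pmod{p^s}.\]
\end{lem}
\begin{proof}
The group $\mathfrak D_\nu$ preserves the weights, contains the inertia group of $w$, and induces all permutations of each family. We may discard its orbits of length divisible by $p^s$.

The length of the inertia orbit of $\varphi$ is the inseparable residue degree of its field of moduli, a power of $p$. Suppose that it is less than $p^s$. Fixing a point over a base point gives a field of definition of inseparable residue degree at most $p^s|G|$. This bounds $\ker\mathrm{KS}$, so Proposition~\ref{few} applies. Each component then carries a clean probe, where $A\le C_G(\gamma)$. We only count covers with $\gamma$ in the support of $z_1$, so $\varphi$ is $w$-abelian.

If a bounded number $j>0$ of the points of some family are not clean, the orbit length is divisible by $\binom nj$, hence by $p^s$. If $\varphi$ is not $\nu$-abelian, then it is not $\nu_{t'}$-abelian for suitable rational $t'$ near $t$, by Lemma~\ref{wt}(2). For such $t'$, the group $\mathfrak D_{\nu_{t'}}$ acts on the covers through a subgroup of $\mathfrak D_\nu$. So this orbit is discarded too.

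It remains to discard the covers with clean marked points that are not $w$-tame. Near a probe with parameter $y$, the model is \'etale locally induced from $\mathcal Y_0[y^{1/m}]$. Here $\mathcal Y_0$ is an $A$-cover and $m$, the order of $\gamma$, is prime to $p$. Replace $y$ by $y-\tau$, with one formal variable $\tau$ for each probe. Away from the probe, the old and new models are canonically isomorphic modulo every power of $\tau$. Gluing and Grothendieck's existence theorem give a deformation of $\varphi$ in which the probes move freely and the outline is constant.

Hurwitz spaces are \'etale over the moduli of marked curves in characteristic $0$, so this deformation is the Taylor expansion of $\varphi$ in the probes. An algebraic function with constant Taylor expansion in some variables is algebraic over the remaining ones. So the outline is defined over $\bar\ka_0$, the algebraic closure of the residue field of the moduli without probes.

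Let $\mathfrak B\le\mathfrak D_w$ fix $\bar\ka_0$ and each probe. It preserves $\wt_{w,\nu}$ by Lemma~\ref{wt}(4). Take a component with $p$ dividing $|H/C_H(A)|$. On the product of the fibres of $Z$ over $n$ probes, $\mathfrak B$ acts as the full group $(H/C_H(A))^n$.

At each probe, the $H$-orbit of the $C_G(A)$-class of $\gamma$ has length divisible by $p$. Otherwise a $p$-element of $N_G(A)\cap C_G(\gamma)$ would act non-trivially on $A$, whereas $C_G(\gamma)$ has abelian Sylow $p$-subgroups. An outline has boundedly many automorphisms, so the $\mathfrak B$-orbit of $\varphi$ has length divisible by $p^s$.
\end{proof}

\begin{prop}\label{flow}
For $w=\nu_0$ we have $|G|Z_G(\Gamma)\equiv\sum_{\varphi\ w\text{\rm-good}}\wt_{w,\nu_{0+}}(\varphi)\pmod{p^s}$.
\end{prop}
\begin{proof}
Lemmas~\ref{negl} and~\ref{wt}(3) give $\Psi(\nu_{t\pm})\equiv\Psi(\nu_t)$ for rational $t>0$. By constructibility and the compactness of $[0,\infty]$, we get $\Psi(\nu_{0+})\equiv\Psi(\nu_\infty)$.

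The valuation $\nu_\infty$ first specializes $\varphi$ to a cover of the generic curve of type $\Gamma$ in characteristic $0$, and then reduces it modulo $p$. Apply Proposition~\ref{few} to each $X_v$, with its nodes marked. As before, we may discard the covers that are not $\nu_\infty$-abelian from the topological count.

For the others, Proposition~\ref{spec}(3) and the connectedness of Milnor fibres show that the label at $z$ is $\iota(\gamma_p)$, for the monodromy $\gamma$ at any node specializing to $z$. The last part of the proof of Lemma~\ref{wt}(3) then identifies structures with the reductions in the topological count. So $\Psi(\nu_\infty)\equiv|G|Z_G(\Gamma)$, and Lemma~\ref{negl} at $t=0$ concludes the proof.
\end{proof}

\subsection{Fields of moduli}
Let $w=\nu_0$ and $\ka=k(\cM_k)$. For a $w$-good cover $\varphi$, let $T(\varphi)$ be the divisor on $X_w$ supported on the images of the points that are not clean. Each point is given as multiplicity its inseparable degree over the residue field of the field of moduli of $\varphi$.

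Call a marked point \emph{deep} if it is a probe or its family has $u\in\Phi(D)$. Let $\ka_1$ be the function field of the moduli without deep points. Adjoin the deep points to $\ka_1^{\rm sep}$, and let $\ka_2$ be the maximal Galois extension of degree prime to $p$ of the result. Let $\mathfrak B'\le\mathfrak D_w$ be the subgroup fixing $\ka_2$.

\begin{prop}\label{sharp}
Let $\varphi$ be $w$-good with some $\wt_{w,\nu}(\varphi)\ne0$. Then its inertia groups are conjugate to $D$, and $T$ and all $\wt_{w,\nu}$ are constant on $\mathfrak B'\varphi$. If $m=\deg T(\varphi)$, then $|\mathfrak B'\varphi|\,T(\varphi)$ is $p^a$ times a divisor rational over $\ka^{\rm sep}$, where
\[a\ge(2d-r)(g-1)+m/|G|^2-c_2\]
and $c_2$ depends only on $G$.
\end{prop}
\begin{proof}
Over the fixed field of $\mathfrak B'$, the cover with a rational point is defined over an extension of degree $j|\mathfrak B'\varphi|$, with $j\le|G|$. Its residue field $\ka'$ has the same degree over $\ka_2$. We apply Section~\ref{S4} to sufficiently large finitely generated subfields.

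\emph{Step 1: residues.}
Choose a component $Y'$ and a connected component of its closure over the root. At the points of the family $u=1$, the group $A$ and the image of $f_v$ centralize an element of the support of $z_V$. So we may assume that $f_v$ is the inclusion and $A\le D$. Since $\iota(A)=V$, we get $A=D$.

By Sylow's theorem, the element $\gamma_p$ at a point of the family $u$ is conjugate to $u$ under $N_{G_V}(D)$. This group acts trivially on $D/\Phi(D)$ and on $\Phi(D)/\Phi^2(D)$. Call an element \emph{frequent} if it occurs as $\gamma_p$ on $Y'$ over at least $n/|D|$ marked points. Then the frequent elements generate $D$, and those in $\Phi(D)$ generate $\Phi(D)$.

Let $\bar E$ be the Galois group of $Z\to X_w$. View $(f_\la)$ as an $\bar E$-invariant element $f$ of $\ka'(Z)^\times\otimes D$. By Kummer theory at the clean points, its divisor outside $T$ is $\sum_z\gamma_p(z)\,z$.

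\emph{Step 2: absolute forms.}
Let $\Omega_\la=df_\la/f_\la$ be the absolute differential. By Proposition~\ref{spec}(1), it is a section of the pull-back of $\cE$. Suppose that at some point $\Omega_\la\ne0$ for every $i$ and every $\la\in\Irr(D_i)$ of order $p^{e_i}$. Proposition~\ref{spec}(2), for a general $\partial$, shows that $\Omega_1(D_i)$ is central in $G_z$. The quotient by $\Omega_1(D_i)$ has the same forms, so by induction $D\unlhd G_z$. Hence over every point of $T$ one of these forms vanishes.

Take $\la_1,\dots,\la_r$ forming bases of the groups $\Irr(D_i)$. There is no non-trivial relation $\sum h_j\omega_{\la_j}=0$ in which the $h_j$ are sections of a line bundle of bounded degree. Indeed, for a frequent $u$, the section $\sum h_j\log\la_j(\iota(u))$ would have too many zeros to be non-zero, and these $\iota(u)$ span $V$.

Let $\cV\subset\cE$ be the saturated subsheaf whose pull-back is generically spanned by the $\Omega_{\la_j}$. Its degree is bounded by Lemma~\ref{slope}(1). Cramer's rule and the previous paragraph show that $\cV$ has rank $r$, and that $H^0(\cV\otimes\omega)$ injects into $H^0(\omega^2(\cD))$. The image lies in $\ker\mathrm{KS}$ and has no poles at deep points. Since $\bigwedge_j\Omega_{\la_j}$ vanishes over $T$, we have $\deg\cV\ge m/|G|^2$. By Riemann--Roch,
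\begin{equation}\label{ker}
\dim\ker\bigl(\Omega_{\ka_1/k}\otimes\ka'\to\Omega_{\ka'/k}\bigr)\ge r(g-1)+m/|G|^2 .
\end{equation}

\emph{Step 3: the points of $T$ are algebraic over $\ka_1$.}
Let $m'$ be their number. Fix these points and the unmarked curve. This fixes the tame cover $Z$. Let $\mathfrak m$ be the divisor on $Z$ over $T$ with multiplicities $\max(2,e_z)$, where $e_z$ is the ramification index. Let $U$ be the unipotent part of the generalized Jacobian $\Pic_{\mathfrak m}$.

The map $U/pU\to\Pic_{\mathfrak m}/p$ has finite kernel and cokernel. The class of $\sum\iota(\gamma_p(z))z$ in $(\Pic_{\mathfrak m}\otimes V)^{\bar E}$ is the image of the jet of $f$ along $\mathfrak m$. Each point of $T$ imposes a non-trivial condition on this invariant jet.
\begin{itemize}
\item If $e_z=1$, the condition is the vanishing found in Step 2.
\item If $e_z>1$, every $\omega_\la$ vanishes to order at least $e_z-1$, so the jet is a $p$-th power. Non-trivial invariant jets exist. Indeed, the exponents of the tangent character occurring in $V\otimes k$ are stable under division by $p$ modulo $e_z$, so the least positive one is prime to $p$.
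\end{itemize}
So the class lies in a subvariety of codimension at least $m'$.

The map from the marked points on $Z$ to this class has equidimensional fibres. To see this, vary only the points belonging to $r$ frequent generators. The map is then a composite of a finite map, of the affine bundles $\operatorname{Sym}^{n'}(Z\setminus\mathfrak m)\to\Pic^{n'}_{\mathfrak m}$ with $n'$ large, and of a surjective homomorphism.

Thus fixing $T$ lowers the transcendence degree of the non-deep points by at least $m'$. This proves the claim. There are finitely many logarithmic forms with given poles, so $Z$ and the $\omega_\la$ are also defined over $\bar\ka_1$. The points of $Z$ over the deep points are fixed by $\mathfrak B'$, since $p\nmid|\bar E|$. So $\mathfrak B'$ fixes the outline, and hence $T$ and the weights.

\emph{Step 4: the degree.}
Let $x$ be a point of $T$. It is purely inseparable over $\ka_2$, and
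\[[\ka'(x):\ka_2(x)]=\operatorname{length}\bigl(\ka'(x)\otimes_{\ka_1^{\rm sep}(x)}\bar\ka_1\bigr)\cdot[\ka'\bar\ka_1:\ka_2\bar\ka_1].\]
Adjoining $x$ lowers the dimension in \eqref{ker} by at most one. Adjoining the $p$-th roots of a $p$-basis then shows that the length is a power of $p$ with exponent at least $r(g-1)+m/|G|^2-1$.

For the second factor, let $\mathcal J$ be the Jacobian of $Z$ and $p^e$ the exponent of $D$. Choose frequent generators $u_j$ of $\Phi(D)$, and make all other marked points constant. The points belonging to the $u_j$ give independent generic points $\xi_j$ of $\mathcal J$, and generate a regular extension of the field of the $\xi_j$. The divisor of $f$ shows that the $\bar E$-norm of $\sum\xi_j\otimes u_j$ dies in $\mathcal J\otimes D$ over $\ka'$.

The $p^e$-th roots of $(\xi_j)$ form an integral torsor. So the second factor is divisible by the order of the image of the homomorphism of finite group schemes
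\[\textstyle\prod_j\mathcal J[p^e]\to\mathcal J[p^e]\otimes D,\qquad (a_j)\mapsto\operatorname{Norm}_{\bar E}\bigl(\sum_ja_j\otimes u_j\bigr).\]
This image is $p(\mathcal J[p^e]\otimes D)^{\bar E}$. Its order is $\prod_ip^{(e_i-1)b_i}$, where
\[b_i=\dim\bigl(H^1_{\rm dR}(Z)\otimes\Omega_1(D_i)\bigr)^{\bar E}\ge(2g-2)\operatorname{rank}D_i\]
by the Chevalley--Weil formula. So the second factor is divisible by $p^{(d-r)(2g-2)}$.

Finally, the coefficient of $x$ in $j|\mathfrak B'\varphi|T(\varphi)$ is divisible by $[\ka'(x):\ka_2(x)]\,[\ka_2(x):\ka_2]$, and $[\ka_2(x):\ka_2]\,x$ is rational over $\ka^{\rm sep}$.
\end{proof}

\subsection{Degrees of divisors}
Schr\"oer \cite[Thm.~5.1]{Sc} proved that, over any field and in genus at least $3$, the Picard group of the generic pointed curve is freely generated by the canonical class and the marked points.

\begin{lem}\label{fran}
Every line bundle on the universal curve over $\cS_k$ has degree divisible by $p^M$.
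\end{lem}
\begin{proof}
Fix all components but $X_v$. By Schr\"oer's theorem, the restriction to $X_v$ is $\omega(\text{nodes})^{a}(\sum b_ix_i)\otimes\mathcal N$. Here the $x_i$ are the nodes and marked points, and $\mathcal N$ comes from the base. By symmetry, $b_i$ is constant on each family. The restriction to a node $x_i$ is $\mathcal N\otimes\psi_i^{-b_i}$, where $\psi_i$ is the cotangent line.

As all valencies are even, $x_i$ is joined to another node $x_j$ of $X_v$ by a loop or through the fixed components. So $b_i\psi_i-b_j\psi_j$ is algebraically equivalent to zero. Now fix the curve $X_v$ and move its special points. In the N\'eron--Severi group of a power of $X_v$, the classes $\psi_i$ are independent modulo the diagonals. Hence $b_i=0$ at the nodes, and the degree on $X_v$ is $ah_v$ plus a multiple of $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cong}]
Fix $m>0$ and $0\ne\alpha\in\cO$. For an admissible refinement $\nu$ of $w$, let $\Theta_\nu$ be the sum of the $T(\varphi)$ over the $w$-good covers with $\deg T(\varphi)=m$ and $\wt_{w,\nu}(\varphi)=\alpha$.

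Let $R$ be the strict henselization of $\cM_k$ at a point of $\cS_k$, embedded in $\bar\ka$. The valuations of $\bar\ka$ dominating $R$ form a connected space, by Zariski's connectedness theorem. By Lemma~\ref{wt}(3), $\Theta_\nu$ is constant on this space and is compatible with generization in $\cS_k$. In particular it is Galois invariant over $R$.

By Proposition~\ref{sharp}, $p^{-a}\Theta_\nu$ is a rational divisor, for some $a$ satisfying the inequality there. Its closure is a Cartier divisor, since the universal curve is regular. These compatible \'etale local divisors define a line bundle on the universal curve over $\cS_k$. By Lemma~\ref{fran}, $m$ times the number of covers in the sum is divisible by $p^{a+M}$. Now $m/|G|^2-\log_pm$ is bounded below. So the covers with $T\ne0$ contribute zero to Proposition~\ref{flow}, to the required precision.

If $T(\varphi)=0$, the components of $Y_w$ are disjoint. Those with inertia group $D$ then give a canonical reduction of $\varphi$ to $N$. Conversely, such covers for $N$ induce such covers for $G$, with the same automorphisms. By Step~1, a structure of non-zero weight takes values $N$-conjugate to the inclusions on this reduction. So the weights agree, and the remaining sums for $G$ and $N$ are equal.
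\end{proof}

\section{From Frattini systems to isotypies}\label{S6}

\subsection{Transitive subgroups}
In this subsection we write $V$ additively. Let $T\le V$, and now let $F=E_T$ and $U=[V,F]$. Assume that $F$ is transitive on $U\setminus\{0\}$. Note that $F$ consists of all $y\in E$ with $[V,y]\le U$.

By Huppert and Hering \cite{Hu,He}, a $p'$-subgroup of $\mathrm{GL}_m(p)$ that is transitive on non-zero vectors satisfies one of the following:
\begin{itemize}
\item it lies in $\Gamma\mathrm L_1(p^m)$;
\item $m=2$;
\item $p^m=3^4$, and it has a normal extraspecial subgroup of order $32$ with quotient contained in $5{:}4$.
\end{itemize}

\begin{lem}\label{cells}
One of the following holds.
\begin{enumerate}[\rm(a)]
\item $F$ centralizes every conjugate of $U$ other than $U$.
\item $|U|=p\in\{3,5\}$, and the normal closure of $F$ is a direct product of reflection groups acting on independent planes. They are dihedral of order $8$ if $p=3$, and are the Shephard--Todd group $G_8$ if $p=5$.
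\end{enumerate}
\end{lem}
\begin{proof}
Let $(U_1,F_1)$ be another conjugate, with $F$ not centralizing $U_1$. By complete reducibility, $F_1$ does not centralize $U$. Put $q=|U|=p^a$ and $m=\dim(U+U_1)\le2a$, and suppose that $q>3$.

Each coset of $U$ in $U+U_1$ has one $F$-fixed vector, and $F$ is transitive on the rest. The same holds for $U_1$ and $F_1$. Call a vector ordinary if neither group fixes it. If $U\cap U_1\ne0$, any coset of $U$ meets any coset of $U_1$ in an ordinary vector. If $U\cap U_1=0$, each coset contains at least $q-1-q/p>q/2$ ordinary vectors. In both cases $\langle F,F_1\rangle$ is transitive on the non-zero vectors of $U+U_1$. Its point stabilizers have order at least $q-1$.

In $\Gamma\mathrm L_1(p^m)$ this gives $p^a-1\le2a$, which is false. In the case $3^4$, the group $F$ would be a whole point stabilizer, regular of order $8$ on $U\setminus\{0\}$ and with a cyclic quotient of order $4$. So $F$ would be cyclic, and a generator would have Brauer character value $2\pm\sqrt{-2}$. But on the normalizer of an extraspecial $2$-group the squared modulus of such a value is $0$ or a power of $2$.

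So $m=2$, and two reflections of order $p-1$ generate an irreducible $p'$-group. Lifting to characteristic $0$, the list of \cite{ST} gives $p=5$. Thus $|U|=p\le5$ whenever (a) fails. The same list gives the irreducible $p'$-groups of rank at least two generated by reflections of order $p-1$ over $\mathbb F_p$, and these are the groups in (b).
\end{proof}

\begin{lem}\label{twist}
Let $\Sigma\subset\Irr(\tilde F)$ be $N_E(U)$-stable. Suppose that the characters $\Ind_{\tilde F}^{U\tilde F}\sigma$, $\sigma\in\Sigma$, are orthogonal and of squared norm $2$. Then the block $\theta$ of $V\rtimes\tilde E$ has a self-isotypy $\tau$ such that
\begin{itemize}
\item $\tau^T$ is the product of the reflections in the vectors $\zeta\otimes\Ind\sigma$, for $\zeta\in\Irr(C_V(F))$ and $\sigma\in\Sigma$;
\item $\tau^Q=1$ unless $E_Q$ contains a conjugate of $F$.
\end{itemize}
\end{lem}
\begin{proof}
Assume $\Sigma\neq\emptyset$. Let $F^*$ be the normal closure of $F$, and $\mathcal A$ the block algebra of $\theta$ in $V\rtimes\tilde F^*$. We construct a $\mathbb Z/2$-graded $p$-permutation $\mathcal A$-bimodule $X$, with vertices in the diagonal of $V$ and a compatible diagonal action of $\tilde E$. Each of its Brauer quotients will have the character of an invertible graded bimodule in characteristic $0$, with its diagonal action.

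Induce $X$ to a bimodule for $V\rtimes\tilde E$, and let $\tau^Q$ be given by the Brauer quotient at the diagonal of $Q$. Induction preserves invertibility \cite{Ma}, so $\tau^Q$ is an isometry. The character formula for Brauer quotients gives \eqref{iso}; see \cite{BX}.

(a) For a set $S$ of conjugates of $U$, let $\varepsilon_S$ be the product of the corresponding conjugates of $\sum_{\sigma\in\Sigma}e_\sigma$. Let $\mathcal A_S$ be generated by $\tilde F^*$ and the vectors fixed by the corresponding conjugates of $F$. Put
\[X=\bigoplus_S\mathcal A\varepsilon_S\otimes_{\mathcal A_S}\mathcal A,\]
with $S$ in degree $|S|$ and with $\tilde E$ acting by the sign rule.

In characteristic $0$ this underlies the tensor product of the two-term complexes $\mathcal A\varepsilon_{\{U\}}\otimes_{\mathcal A_{\{U\}}}\mathcal A\to\mathcal A$. Each has invertible cohomology: on $U\tilde F$ it exchanges, with a shift, the two constituents of each $\Ind\sigma$, and fixes the other simple modules. The Brauer quotient at $Q$ is the same construction in the centralizer, for the conjugates of $F$ that centralize $Q$. This gives all the assertions.

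(b) Here $\Sigma$ is a single linear character. After enlarging the centre of $\tilde E$, its kernel is a lift of $F$. The resulting lifts of the reflections are permuted by conjugation, so they satisfy the defining relations of $F^*$. Hence we may take $F^*\unlhd\tilde E$ and $\sigma=1$. It suffices to construct $X$ for one plane $P$, with group $F_P$, and then take the tensor product with the sign rule. The normalizer acts on $P$ through $G_8$ or through $SD_{16}$.

For $u\ne0$, identify the virtual Brauer characters of the centralizer of $u$ with $\mathbb Z^p/(1,\dots,1)$. Here $\epsilon_1=1,\epsilon_2,\dots,\epsilon_{p-1}$ are the linear characters and $-\epsilon_0$ is their sum. The required local map exchanges $\epsilon_0$ and $\epsilon_1$.

For $p=5$, the $u$-sections of the $20$ irreducible characters of $P\rtimes G_8$ are, up to sign, each $\epsilon_i$ twice and each $\epsilon_i+\epsilon_j$ with $i<j$ once. Indeed, the characters of $G_8$ of degree at most $3$ give the non-empty proper subsums of $\epsilon_1+\dots+\epsilon_4$. The two of degree $4$ give $-\epsilon_0$, and the four induced characters give $-\epsilon_1,\dots,-\epsilon_4$. For $p=3$ there are two classes of $u$, and the nine characters give the nine pairs $\pm(\epsilon_i,\epsilon_j)$.

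In both cases a signed permutation $\tau_0$ of the characters induces the required local maps. For $p=3$ it is unique, so it is $SD_{16}$-invariant and extends to the diagonal action.

Let $X_0$ be $\cO[PF_P]$ in even degree. In odd degree take $\cO[PF_P]\varepsilon_\ell\otimes\cO[PF_P]$ for each $F_P$-class of lines $\ell\le P$. Here $\varepsilon_\ell$ is the trivial idempotent of the reflection group $F_\ell$ of $\ell$, and the tensor product is over $C_P(F_\ell)\rtimes N_{F_P}(\ell)$.

The Brauer quotients of $X_0$ at non-trivial subgroups are those of (a). So the characters of $X_0$ and $\tau_0$ agree on $p$-singular elements. For $p=3$ the outer coset has no such elements, because $SD_{16}\setminus D_8$ acts without fixed points. The difference is therefore a virtual projective character. Adding it to $X_0$ gives $X$.
\end{proof}

Under the identification $L/\Phi(D)=V\rtimes\tilde E$ we have $\delta^x=t_xd^x$. So if $I$ is a Frattini system, then so is $I\tau$.

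\subsection{The extension step}
Let $C=\hat C<D$, $F=E_C$ and $D'=[D,F]$. Let $T\le\Omega_1(C)$ satisfy $\hat T=C$.

\begin{prop}\label{ext}
Let $I$ be a Frattini system. Suppose that isometries $J^Q$, for $T\le Q\not\le C$, satisfy \eqref{iso}, are $N_E(T)$-equivariant, coincide when their groups $G_Q$ coincide along an inclusion, and extend $I^Q$ when $Q\le V$. Then, possibly after replacing $I$ by some $I\tau$ from Lemma~\ref{twist}, the map $I^T$ extends to an $N_E(T)$-equivariant bijective isometry $J\colon R_L(T)\to R_G(T)$. It commutes with $\zeta*$ for $\zeta\in\Irr(C)$, and $d^uJ=J^{Tu}d^u$ for $u\notin C$.
\end{prop}
We use this only for $T=\Omega_1(C)$, and for $T=1$ when $C=C_D(E)$. In both cases $N_E(T)=N_E(C)$.
\begin{proof}
Let $R^0\subset R_L(T)$ consist of the virtual characters whose sections in $C$ vanish. Lemma~\ref{glue} gives an isometry $\Delta\colon R^0\to R_G(T)$. Let $\Pi$ be the projection onto the sections outside $C\times\Phi(D')$.

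Let $X_j$ be the group of characters of $D'$ of order dividing $p^j$. Let $R_j$ be spanned by the $\zeta\otimes(\la,\rho)$ with $\zeta\in\Irr(C)$ and $\la\in X_j$. For $j\ge1$, the span of $R_j$ is $\Pi$-stable. We construct isometric embeddings $J_j\colon R_j\to R_G(T)$, commuting with all $\zeta*$, such that
\[\Pi J_j=\Delta\Pi,\qquad J_j=\Delta\ \text{ on }R_j\cap R^0 .\]

Put $J_1(\zeta\psi)=\zeta*I^T\psi$. Compatibility of $I$ with the $\delta^x$ shows that this is well defined and gives $\Pi J_1=\Delta\Pi$. Characters in different cosets of $\Irr(D/\Phi(D))$ have orthogonal non-zero $\Pi$-parts, so $J_1$ is isometric. If $\xi\in R_1\cap R^0$, then $\xi=\Pi\xi$, and comparing norms gives $J_1\xi=\Delta\xi$.

Suppose that $J_j$ is given. For $\la$ of order $p^{j+1}$ and $\rho\in\Irr(\tilde F_\la)$, put $\alpha=\Ind_{\tilde F_\la}^{\tilde F}\rho$ and $\xi=(\la,\rho)-\alpha\in R^0$. Write
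\[\Delta\xi=J_j(y-\alpha)+\chi,\qquad y\in R_j,\quad\chi\perp J_j(R_j).\]
We want to show that $y=0$.

The element $y$ is orthogonal to $R_j\cap R^0$. So there are virtual characters $\eta_\zeta$ of $\tilde F$ with
\[y=\sum_\zeta\ \sum_{\mu\in X_j/F}\zeta\otimes(\mu,\Res\eta_\zeta).\]
Then $\Pi y=0$ and $\Pi\chi=\Delta\Pi(\la,\rho)\ne0$. Thus $\|\chi\|\ge1$. As $\|\Delta\xi\|^2=1+\|\alpha\|^2$, we get $\|y\|^2\le2m$, where $m=\langle\eta_1,\alpha\rangle$.

Assume first that $F_\la=F_{\la^p}$. Then $m$ is the coefficient of $(\la^p,\rho)$ in $y$, so
\[\|\eta_1\|^2+m^2\le\|y\|^2\le2m .\]
Hence either $y=0$, or $y=\sigma+(\la^p,\rho)$ for an irreducible $\sigma$ extending $\rho$. In the second case $F$ is transitive on $X_j\setminus\{1\}$, so $j=1$.

The characters $\sigma$ that arise in this way form a set $\Sigma$ as in Lemma~\ref{twist}. Indeed, $y$ depends only on $(\la^p,\rho)$, by the next paragraph, and the construction is equivariant. Since $\langle\alpha,y\rangle=1$ and $\alpha$ is orthogonal to the other reflection vectors, $\tau^T(y-\alpha)=-\alpha$. So $y=0$ after replacing $I$ by $I\tau$. This does not change $I^Q$ for $T\le Q\not\le C$.

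For general $\la$, coprime action gives $\la'\in\la X_1$ with $F_{\la'}=F_{\la^p}$. The difference $(\la,\rho)-(\la',\Ind\rho)$ is fixed by $\Pi$, so its image under $\Delta$ is orthogonal to $J_j(R_j)$. Hence both terms give the same $y$, and $y=0$ in all cases.

Now $J_{j+1}(\zeta\otimes(\la,\rho))=\zeta*\chi$ defines the next map. For large $j$ we obtain an isometric embedding $J$ that agrees with $\Delta$ on $R^0$. Taking adjoints gives the relations for $u\notin C$. An irreducible character orthogonal to the image would have zero sections outside $C$, so $J$ is surjective.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{main}]
We use induction on $|G|$, so that Lemma~\ref{W} applies. We keep its notation $Z_0$ and $Z$. Let $J^D(\la)=\la*\chi_0$, where $\chi_0$ is the canonical character of $e_D$.

If $E=1$, compose $J^D$ with the maps of Lemma~\ref{W} and use Remark~\ref{central}. So assume $E\ne1$, and take a Frattini system $I$ from Proposition~\ref{frat}.

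We treat the conjugacy classes of subgroups $C=\hat C$ in order of decreasing size. For $C\ne Z$ we construct $J^C$ and put $J^Q=W_{Q,C}J^C$ whenever $\hat Q=C$. By Lemma~\ref{W}(1), the relations \eqref{iso} for $C$ imply those for $Q$. We arrange that $J^Q$ extends $I^Q$ for $Q\le V$.

It suffices to arrange this for $Q=\Omega_1(C)$. For a smaller $Q$ with $\hat Q=C$, downward induction shows that $\delta^xI^Q=\delta^xJ^Q$ for $x\notin Q$. The elements $x\in Q$ account for at most $1/p$ of the squared norm, so (N) applies.

\emph{The case $C=D$.} We have $I^V(1)=\pm J^V(\la_0)$ for some $E$-invariant $\la_0\in\Irr(D)$. Replace $I$ by $\pm\la_0^{-1}*I$. Then $J^V$ extends $I^V$.

\emph{The case $Z<C<D$.} Apply Proposition~\ref{ext} with $T=\Omega_1(C)$, and put $J^C=W_{T,C}^{-1}J$. By Remark~\ref{central}, it satisfies \eqref{iso} for all $u$. Transport it to the conjugates of $C$. The correction $\tau$ is trivial on the classes already treated.

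\emph{The case $C=Z$.} Apply Proposition~\ref{ext} with $T=1$, and put $J^Q=J$ for $Q\le Z_0$. If $Z=Z_0$, Remark~\ref{central} completes the proof.

Otherwise put $J^Z=W^{-1}J$. It satisfies \eqref{iso} for $u=zu'$ with $z\in Z\setminus Z_0$ and $1\ne u'\in[D,E]$. So the central characters of $\psi$ and $J^Z\psi$ have constant ratio on $Z\setminus Z_0$. As $|Z:Z_0|\ge3$, they are equal. Hence \eqref{iso} holds for $J^Z$ and all $u\notin Z$, and then for all $u$ by Remark~\ref{central}.

Put $J^Q=W_{Q,Z}J^Z$ for the non-central $Q\le Z$. Then $J$ satisfies \eqref{iso} for $u\in Z\setminus Z_0$ by Lemma~\ref{W}(2), and for $u\in Z_0$ by Remark~\ref{central}. This is the required isotypy.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Hypothesis (S) holds with the single subgroup $K_1=G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
For $p=2$ this is \cite{FH}, so let $p$ be odd. Passing to $G/O_{p'}(G)$ does not change the principal blocks of the centralizers of $p$-subgroups. So assume $O_{p'}(G)=1$.

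By the classification, $O^{p'}(G)$ is the direct product of $O_p(G)$ and non-abelian simple groups \cite[\S5]{FH}. Moreover, abelian Sylow subgroups of simple groups are homocyclic; see \cite{FF} and \cite[\S4.10]{GLS}. The group $G$ acts on $O_p(G)$ through a $p'$-group, so $O_p(G)$ is a direct product of homocyclic normal subgroups of $G$. These subgroups, together with the products of the $G$-orbits of simple factors, satisfy (S). Now apply Theorem~\ref{main}.
\end{proof}

\end{document}
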